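\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\kk}{\Bbbk}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BH}{\mathbb{H}}
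\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\be}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\bt}{\boxtimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\mop}{\mathrm{mop}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\BrTens}{\mathbf{BrTens}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\FPdim}{FPdim}

\begin{document}
\title[Witt equivalence without finiteness assumptions]{Lagrangian algebras and Witt equivalence without finiteness assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Lagrangian algebra criterion for Witt triviality, and the uniqueness of completely anisotropic representatives, from finite tensor categories to all presentable categories generated by compact dualizable objects. For the trivializing category it is enough to be a module category with one finite dimensional simple object. Some hypothesis is needed: in odd characteristic, a subgroup of finite index in the Witt group of metric groups is trivialized by general presentable categories.
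\end{abstract}
\maketitle

\section{Introduction}
A braided fusion category is a Drinfeld center exactly when it is non-degenerate and contains a Lagrangian algebra. This theorem of Davydov, M\"uger, Nikshych and Ostrik \cite{DMNO} underlies their theory of the Witt group, where each class has a unique completely anisotropic representative. By the work of Shimizu and Yadav \cite{SY1,SY2} and of Ostrik and Utiralova \cite{OU}, both statements hold without semisimplicity. D\'ecoppet and Stroi\'nski \cite{DS} showed that the Witt group stays the same if one also allows centers of finite categories in which only the projective objects have duals. In all these results every category involved is finite.

Brochier, Jordan, Safronov and Snyder \cite{BJSS} proposed a setting with no finiteness at all. It is the Morita $4$-category $\BrTens$ of presentable braided categories, whose Picard group receives a homomorphism from the Witt group. An equivalence $\C\simeq\Z(\A)$ is replaced there by a {\em trivialization}, that is, a monoidal category $\A$ which is an invertible $1$-morphism from $\C$ to $\Vect$. For finite tensor categories the two notions agree. They asked whether a finite category with a trivialization is the center of a finite tensor category, and whether each invertible object is equivalent to a finite one \cite[Questions 4.4 and 4.6]{BJSS}.

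Our first result answers both questions positively for {\em rigid} categories, by which we mean those generated by compact dualizable objects. It holds over any algebraically closed field. A rigid braided category has a rigid trivialization if and only if it is the ind-completion of a non-degenerate finite category with a Lagrangian algebra (Theorem~\ref{main}). Thus finiteness is now a conclusion. It follows that the Picard group of rigid braided categories is the Witt group of finite ones, and that each of its classes has a unique completely anisotropic representative (Corollary~\ref{witt}). The main step needs no duals in $\A$: it is enough that $\A$ be a category of modules with a single finite dimensional simple object (Theorem~\ref{point}).

One would like to have the criterion with no hypothesis on $\A$. Our second result shows that this is impossible. In odd characteristic the Witt group of metric groups is infinite, but its image in $\Pic(\BrTens)$ has order at most $16$ (Theorem~\ref{collapse}). For instance the three-fermion category, whose complex counterpart has central charge $4$, has a trivialization. The construction uses supersingular abelian varieties, and this theorem is proved only in odd characteristic.

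The proof of the first result rests on the theorem of Coulembier, Stroi\'nski and Zorman \cite{CSZ} that simple algebras are exact. We owe to \cite{OU,DS} the idea of using it to extract an exact module category. The second construction borrows twisted convolution from Freed, Hopkins, Lurie and Teleman \cite{FHLT}, metric groups of skew-symmetric biextensions from Drinfeld and Datta \cite{Da}, slopes from Mukai \cite{Mu1}, and the approximation of irrational slopes from Polishchuk \cite{Po}. Other enlargements of the world of fusion categories with a similar purpose are studied in \cite{He,FST,SVD}.

\section{Preliminaries}
The base field $\kk$ is algebraically closed. Its characteristic is arbitrary until Section~\ref{super}. All categories and functors are $\kk$-linear.

\subsection{Finite tensor categories}\label{finite}
We follow the terminology of \cite{EGNO}. Let $R\ne0$ be an algebra in a finite tensor category $\C$. By \cite[Theorem 7.1]{CSZ}, if $R$ has no non-zero nilpotent ideals, then it is exact and is a finite product of simple algebras. So if products of non-zero ideals of $R$ are non-zero, then $\M=\C_R$ is an indecomposable exact module category. For such $\M$ and any $0\ne M\in\M$, every object is a quotient of some $c\ot M$ with $c\in\C$. The dual category $\C^*_\M$ is a finite tensor category and $\FPdim(\C^*_\M)=\FPdim(\C)$, see \cite{EO}.

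Let $\C$ be braided and non-degenerate. A simple commutative algebra $A\in\C$ is {\em Lagrangian} if $\FPdim(A)^2=\FPdim(\C)$. Such an algebra exists if and only if $\C\simeq\Z(\B)$ for a finite tensor category $\B$ \cite{SY1,SY2}. Two non-degenerate categories $\C,\D$ are Witt equivalent if and only if $\C\bt\D^\rev$ is such a center, and each Witt class has a unique completely anisotropic representative \cite[Propositions 5.17, 5.18]{OU}. We write $\W_{fin}$ for the group of Witt classes.

The next lemma is a known extension of \cite[Corollary 3.26]{DMNO}.

\begin{lemma}\label{inj}
Let $F:\C\to\D$ be a braided tensor functor between finite braided tensor categories, with $\C$ non-degenerate. Then $\FPdim(\C)\le\FPdim(\D)$, and in case of equality $F$ is an equivalence.
\end{lemma}
\begin{proof}
Let $\D_0$ be the image of $F$, and let $L_\C$, $L_{\D_0}$ be the coends $\int^X X^*\ot X$. The natural map $F(L_\C)\to L_{\D_0}$ respects the Hopf pairings. The pairing on $L_\C$ is non-degenerate \cite[Theorem 1.1]{Sh}, so the map is injective. A coend has the same Frobenius--Perron dimension as its category. Hence $\FPdim(\C)\le\FPdim(\D_0)$, and the claim follows from \cite[Propositions 6.3.3, 6.3.4]{EGNO}.
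\end{proof}

\subsection{Presentable categories}
We work with locally presentable categories, cocontinuous functors and their tensor product $\bt$, with unit the category $\Vect$ of all vector spaces. We write $\End(\A)$ for the category of cocontinuous endofunctors of $\A$. A category which is dualizable for $\bt$ is Grothendieck abelian and has exact products \cite{St,Ka}.

For a small category $\cP$ let $\Mod(\cP)$ be the category of functors $\cP^\op\to\Vect$. These are precisely the categories with enough compact projective objects, and $\Mod(\cP)\bt\Mod(\cP')=\Mod(\cP\ot\cP')$. We call $X\in\Mod(\cP)$ {\em finite dimensional} if each space $X(P)$ is. Equivalently,
\begin{equation}\label{fd}
\kk^I\ot X\longrightarrow X^I\quad\text{is an isomorphism for every set }I.
\end{equation}

\begin{definition}
A category {\em has a finite point} if it is of the form $\Mod(\cP)$ and contains a finite dimensional simple object.
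\end{definition}

The modules over any algebra with a non-zero finite dimensional representation give an example. For categories of comodules the following lemma is in \cite{BCJ}.

\begin{lemma}\label{proj}
Let $\A\ne0$ be a dualizable category generated by a set of compact objects with finite dimensional $\Hom$ spaces between them. Then $\A$ has a finite point.
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the closure of the generators under finite sums and summands, and let $X\in\mathcal G$. Take the product of all epimorphisms onto $X$ from objects of $\mathcal G$, and pull it back along the diagonal of $X$. This is an epimorphism $Y\to X$, since products are exact. As $X$ is compact, some composite $X_1\to Y\to X$ with $X_1\in\mathcal G$ is an epimorphism. It factors through every epimorphism onto $X$.

Among the epimorphisms $X_1\to X$ with $X_1\in\mathcal G$ and with this property, choose one with $\dim\End(X_1)$ minimal. By Fitting's lemma every endomorphism of $X_1$ over $X$ is invertible. Given an epimorphism $Z\to X_1$, there is a map $X_1\to Z$ over $X$. The composite $X_1\to Z\to X_1$ is invertible, so $X_1$ is projective. Thus $\mathcal G$ contains enough compact projectives. A simple quotient of one of them is finite dimensional.
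\end{proof}

\subsection{Trivializations}\label{triv}
The objects of $\BrTens$ are presentable braided categories with cocontinuous tensor product. A $1$-morphism $\E\to\E'$ is a presentable monoidal category $\A$ with a braided functor $\E\bt\E'^{\,\rev}\to\Z(\A)$, and $2$-morphisms are bimodule categories \cite{BJS}.

\begin{definition}
A {\em trivialization} of $\E$ is an invertible $1$-morphism $\E\to\Vect$. A trivialization of a finite category $\C$ is one of its ind-completion $\Ind\C$.
\end{definition}

We use the following facts. Here $\A^\mop$ is $\A$ with the opposite tensor product.
\begin{enumerate}
\item[(a)] If $\A$ is a trivialization of $\E$, then $\A$ is dualizable and the functors $\E\to\Z(\A)$ and $\A\bt\A^\mop\to\End_\E(\A)$ are equivalences \cite[Section 2.3]{BJSS}.
\item[(b)] An invertible $\E$ is dualizable, its M\"uger center is $\Vect$, and $\E\bt\E^\rev\to\Z(\E)$ is an equivalence \cite[Theorems 1.2, 1.4]{BJSS}.
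\item[(c)] If $\C$ is finite and non-degenerate, then $\Ind\C$ is invertible. If $\B$ is a finite tensor category, then $\Ind\B$ is a trivialization of $\Z(\B)$. See \cite[Theorem 1.1]{BJSS} and \cite[Section 4.2]{De}.
\end{enumerate}

\begin{lemma}\label{crit}
Let $\E$ be invertible and let $\A:\E\to\Vect$ be a $1$-morphism whose underlying category is non-zero and dualizable. Assume that the functor $\A\bt_\E\A^\mop\to\End(\A)$ given by left and right multiplication is an equivalence. Then $\A$ is a trivialization.
\end{lemma}
\begin{proof}
We first check that $\End(\A)=\A\bt\A^\vee$ is Morita equivalent to $\Vect$. We need the evaluation $\epsilon:\A^\vee\bt_{\End(\A)}\A\to\Vect$ to be an equivalence, and we know that $\id_\A\bt\epsilon$ is one. Choose cocontinuous functors $x:\Vect\to\A$ and $y:\A\to\Vect$ with $V=yx(\kk)\ne0$. Both composites of $\epsilon$ with $(y\bt\id)(\id\bt\epsilon)^{-1}(x\bt\id)$ are isomorphic to $V\ot-$. So $\epsilon$ is faithful and every vector space is a retract of an object of its image. A morphism $h:\epsilon M\to\epsilon M'$ lifts after applying $x$. Hence $V\ot h$ lifts, and so does $h$. Thus $\epsilon$ is an equivalence.

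In the homotopy category of $\BrTens$, the morphisms $f=\A$ and $g=\A^\mop:\Vect\to\E$ therefore satisfy $fg=\id$. Since $\E$ is invertible, $gf=s\bt\id_\E$ for an endomorphism $s$ of $\Vect$. Then $\id=fgfg=s$, so $f$ is invertible.
\end{proof}

\section{Finite points and Lagrangian algebras}

\subsection{From a finite point to an exact module category}
Let $\C$ be a finite tensor category. Let $\A=\Mod(\cP)$ be a module category over $\Ind\C$, where $\cP$ consists of all compact projectives, and let $X\in\A$ be simple and finite dimensional. For $c\in\C$ the functor $c\ot-$ preserves limits, colimits and $\cP$. Define an ideal of $\cP$ by
\[
\fa=\{f \mid \Hom(f,c\ot X)=0\text{ for all }c\in\C\}.
\]
It is stable under $\C$. Hence $\K=\Mod(\cP/\fa)$ is a module subcategory of $\A$ containing $X$.

\begin{proposition}\label{exact}
We have $\K\simeq\Ind\M$ for an indecomposable exact $\C$-module category $\M$.
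\end{proposition}
\begin{proof}
Let $c_0$ be a projective generator of $\C$. Then $\fa$ is the annihilator of the finite dimensional object $c_0\ot X$, so $\cP/\fa$ has finite dimensional $\Hom$ spaces. Let $P$ be a compact projective object of $\K$ with $\Hom(P,X)\ne0$, and write $[P,-]$ for the internal $\Hom$ with values in $\Ind\C$. The algebra $R=[P,P]$ lies in $\C$, because $\Hom(c_0,R)=\Hom(c_0\ot P,P)$ is finite dimensional.

The category $(\Ind\C)_R$ is the category of modules over the full subcategory of $\K$ on the objects $c\ot P$ with $c$ projective, and $[P,-]$ is restriction to this subcategory. So $[P,X]$ is a simple $R$-module. It is also faithful. Indeed, a morphism $f:c\ot P\to P$ which acts on it by zero satisfies $\Hom(c'\ot f,X)=0$ for all $c'$, and so vanishes by the definition of $\fa$. It follows that products of non-zero ideals of $R$ are non-zero. By Section~\ref{finite}, $\C_R$ is indecomposable and exact.

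Fix $P_0$ with $\Hom(P_0,X)\ne0$ and apply this to $P=P_0\oplus P'$, where $P'$ is any compact projective of $\K$. Then $[P,P']$ is a quotient of some $c\ot[P,P_0]$. It is projective, since $P$ is a retract of $c_0\ot P$, so it is a retract of $c\ot[P,P_0]$. The functor $[P,-]$ is fully faithful on retracts of the objects $c\ot P$. Hence $P'$ is a retract of $c\ot P_0$. Thus the objects $c\ot P_0$ generate $\K$, and $\K\simeq\Ind(\C_{[P_0,P_0]})$.
\end{proof}

\subsection{Splitting the dual category}
\begin{theorem}\label{point}
Let $\C$ be a non-degenerate finite braided tensor category. If $\C$ has a trivialization with a finite point, then $\C$ contains a Lagrangian algebra.
\end{theorem}
\begin{proof}
Let $\A=\Mod(\cP)$ be the trivialization, and let $\fa$, $\K$, $\M$ be as above. We will show that $\C^*_\M$ is a tensor product of two finite tensor categories, one of which has center $\C$.

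An object of $\End_{\Ind\C}(\A)$ is a $\C$-module functor $\cP\to\A$, and limits and colimits of these are computed pointwise. Let $\D$ be the full subcategory of functors that kill $\fa$ and take values in $\K$. It is closed under subquotients, sums and products, and
\[
\D\simeq\End_{\Ind\C}(\K)=\Ind(\C^*_\M).
\]
The unit of $\D$ is the reflection $e$ of $\A$ onto $\K$, and $\D$ is the image of $F\mapsto eFe$. So $e$ is a simple quotient of the identity functor and satisfies \eqref{fd}.

By Section~\ref{triv}(a) we may view $e$ as a finite dimensional simple object of $\A\bt\A^\mop=\Mod(\cP\ot\cP)$. Choose $P$ with $e(P,P)\ne0$. This space is a finite dimensional simple module over $\End(P)\ot\End(P)$, so it is a tensor product of two simple modules. These extend uniquely to simple objects $U,U'\in\A$, whose endomorphisms are scalars. The object $U\bt U'$ is simple and agrees with $e$ at $(P,P)$, so $e\simeq U\bt U'$. Since $e$ is a quotient of $\be\bt\be$, both $U$ and $U'$ are quotients of $\be$. As $\Hom(\be\bt\be,e)=\End(e)=\kk$, we may assume that $\be\bt\be\to e$ is the product of the two quotient maps.

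The tensor product is right exact, so a quotient of $\be$ is an idempotent algebra. Thus the image $\widehat\B$ of $Y\mapsto U\ot Y\ot U$ is a monoidal category with unit $U$. Define $\widehat\B'\subset\A^\mop$ in the same way from $U'$. Then
\[
\D=\widehat\B\bt\widehat\B'
\]
as monoidal categories. The functor $Y\mapsto Y\bt U'$ identifies $\widehat\B$ with a full monoidal subcategory of $\D$ closed under sums and subquotients. Hence $\widehat\B=\Ind\B$, where $\B=\widehat\B\cap\C^*_\M$ is a finite abelian monoidal category with exact tensor product. For $Y\in\B$ the exact functor $Y\ot-$ on $\B$ has a left adjoint $H$. Then $H\bt\id$ is left adjoint to $(Y\bt U')\ot-$, so $H(U)\bt U'$ is a dual of $Y\bt U'$. The same argument applies on the other side. Thus $\B$ is a finite tensor category. Likewise $\widehat\B'=\Ind\B'$ for a finite tensor category $\B'$, and
\begin{equation}\label{prod}
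\FPdim(\B)\FPdim(\B')=\FPdim(\C^*_\M)=\FPdim(\C).
\end{equation}

The functor $c\mapsto c\ot U$ is monoidal and right exact, and it takes values in the dualizable objects of $\widehat\B$, that is, in $\B$. With the half-braidings inherited from $\A$ it is a braided tensor functor $\C\to\Z(\B)$. Similarly we get $\C^\rev\to\Z(\B')$. By Lemma~\ref{inj}, both $\FPdim(\B)^2$ and $\FPdim(\B')^2$ are at least $\FPdim(\C)$. By \eqref{prod} equality holds, so $\C\simeq\Z(\B)$.
\end{proof}

\begin{remark}
By Lemma~\ref{proj}, the theorem applies to every trivialization whose underlying category is the category of comodules over a coalgebra.
\end{remark}

\section{The Witt group of rigid braided categories}

\subsection{Invertible rigid categories}
\begin{definition}
A presentable monoidal category is {\em rigid} if it is generated under colimits by compact objects that have left and right duals.
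\end{definition}

This class contains the cp-rigid categories of \cite{BJS} and the ind-completions of all tensor categories, finite or not.

\begin{lemma}\label{limits}
Let $\A$ be a rigid Grothendieck abelian category.
\begin{enumerate}
\item[(i)] The forgetful functor $\Z(\A)\to\A$ preserves limits.
\item[(ii)] If $\be$ satisfies \eqref{fd}, then $\Hom(P,Q)$ is finite dimensional for $P$ compact and $Q$ dualizable.
\end{enumerate}
\end{lemma}
\begin{proof}
Tensoring on either side with a dualizable $Q$ preserves limits. So if $Z$ is the limit in $\A$ of a diagram in $\Z(\A)$, there are isomorphisms $Q\ot Z\simeq Z\ot Q$, natural and multiplicative in $Q$. By the Gabriel--Popescu theorem they extend uniquely to a half-braiding, which makes $Z$ the limit in $\Z(\A)$. This proves (i). In (ii) the object $Q$ satisfies \eqref{fd}, and hence so does the vector space $\Hom(P,Q)$.
\end{proof}

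\begin{theorem}\label{invfin}
An invertible rigid braided category $\E$ is the ind-completion of a non-degenerate finite braided tensor category.
\end{theorem}
\begin{proof}
We use Section~\ref{triv}(b). The object $\be^I$ has trivial double braiding with the dualizable objects, and hence with all objects. So it is also the product in the M\"uger center $\Vect$, which means that $\be$ satisfies \eqref{fd}. By Lemmas~\ref{limits}(ii) and \ref{proj}, $\E$ has enough compact projectives. They are retracts of finite sums of generators. So they are dualizable and have finite dimensional $\Hom$ spaces.

The tensor product $T:\E\bt\E\to\E$ is identified with the forgetful functor $\Z(\E)\to\E$. So it is conservative and preserves limits. Its left adjoint preserves compact projectives. Fix a compact projective $P\ne0$. Its image under the left adjoint is a retract of $P_1\bt P_1$ for some compact projective $P_1$. Suppose that $\Hom(P_1,X)=0$. Then $\Hom(P,X\ot Y)=0$ for all $Y$. In particular
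\[
\Hom(Q,P^*\ot X)\simeq\Hom(P,X\ot Q^*)=0
\]
for every compact projective $Q$. Thus $T(P^*\bt X)=0$, and $X=0$. Hence $P_1$ is a generator, and $\E=\Ind\C$ for a finite abelian category $\C$.

The category $\C$ is closed under $\ot$, and it contains $\be$ by Lemma~\ref{limits}(ii). The tensor product is exact because $T$ is. Therefore cokernels of maps between dualizable objects are dualizable, and $\C$ is a multitensor category. Its unit is simple, since a product of non-zero objects is non-zero. It is non-degenerate because the M\"uger center of $\E$ is trivial.
\end{proof}

\subsection{The criterion and the Witt group}
\begin{theorem}\label{main}
For a rigid braided category $\E$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\E$ has a rigid trivialization;
\item[(ii)] $\E$ has a trivialization with a finite point;
\item[(iii)] $\E\simeq\Ind\C$, where $\C$ is a non-degenerate finite braided tensor category containing a Lagrangian algebra.
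\end{enumerate}
\end{theorem}
\begin{proof}
Each condition implies that $\E$ is invertible, so $\E=\Ind\C$ as in Theorem~\ref{invfin}. The implication (ii)$\Rightarrow$(iii) is Theorem~\ref{point}, and (iii)$\Rightarrow$(i) follows from Section~\ref{triv}(c). Let $\A$ be a rigid trivialization. The unit of $\Z(\A)=\Ind\C$ satisfies \eqref{fd}. By Lemma~\ref{limits}(i) so does the unit of $\A$. Now Lemmas~\ref{limits}(ii) and \ref{proj} show that $\A$ has a finite point.
\end{proof}

\begin{corollary}\label{witt}
The invertible rigid braided categories, modulo invertible rigid $1$-morphisms, form a group isomorphic to $\W_{fin}$. Each class contains a unique, up to braided equivalence, ind-completion of a completely anisotropic finite category. The Witt group of fusion categories embeds into this group.
\end{corollary}
\begin{proof}
By Theorem~\ref{invfin} it suffices to compare two non-degenerate finite categories $\C$ and $\D$. A $1$-morphism between them is the same as a $1$-morphism from $\C\bt\D^\rev$ to $\Vect$. The two differ by composition with the evaluation of $\D$, which is invertible, so one is invertible if and only if the other is. By Theorem~\ref{main} an invertible rigid one exists if and only if $\C$ and $\D$ are Witt equivalent. The remaining claims follow from \cite[Proposition 5.18]{OU} and \cite[Theorem 5.13]{DMNO}.
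\end{proof}

\section{Trivializations from supersingular abelian varieties}\label{super}
From now on $\kk$ has odd characteristic $p$. We construct trivializations of pointed categories without Lagrangian algebras. The derived category of an abelian variety with a twisted convolution plays the role of a trivialization at the derived level. We turn it into an abelian category by keeping only the morphisms that cross a certain real locus of slopes.

\subsection{Firm modules}
Let $\fI$ be an idempotent ideal in a small category $\T$. A module is {\em null} if $\fI$ kills it. A map of modules is an {\em almost isomorphism} if its kernel and cokernel are null. Put $\widetilde M=M\ot_\T\fI\ot_\T\fI$. The map $\widetilde M\to M$ is an almost isomorphism, and the cocontinuous functor $M\mapsto\widetilde M$ inverts almost isomorphisms \cite{Qu,GR}. A module is {\em firm} if $\widetilde M\simeq M$.

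The firm modules form a coreflective subcategory $\Mod(\T,\fI)$, which is a retract of $\Mod(\T)$ by cocontinuous functors. So it is dualizable, with dual $\Mod(\T^\op,\fI)$, and
\[
\Mod(\T,\fI)\bt\Mod(\T',\fI')=\Mod(\T\ot\T',\fI\ot\fI').
\]

We may assume that $\T$ is additive. A {\em telescope} is the colimit of a sequence of representable modules $h_{T_1}\to h_{T_2}\to\cdots$ with maps in $\fI$. Telescopes are firm. If $M=M\fI$, then every element of $M$ comes from a telescope. The kernel $K$ of a surjection between firm modules satisfies $K=K\fI$, by right exactness. Hence every firm module is a cokernel of a map between sums of telescopes.

\begin{lemma}\label{compare}
Let $f:\T\to\T'$ be a functor such that $f(\fI)$ generates the ideal $\fI'$. Then induction $f_!$ gives a functor $\Mod(\T,\fI)\to\Mod(\T',\fI')$ with a cocontinuous conservative right adjoint. This functor is an equivalence if $f$ is faithful and each composite $f(j')\,u\,f(j)$ with $j,j'\in\fI$ is in the image of $f$.
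\end{lemma}
\begin{proof}
The functor $f_!$ preserves telescopes. Its right adjoint is $M\mapsto\widetilde{f^*M}$. This is conservative because $f^*$ is exact and $f^*M$ is null only if $M$ is. Under the last hypothesis, $\Hom(-,-)\to\Hom(f-,f-)$ is an almost isomorphism of bimodules for the ideal $\fI\ot\fI$. So the unit of the adjunction is invertible.
\end{proof}

\subsection{Slopes}
All abelian varieties below are isogenous to powers of a supersingular elliptic curve $E_0$. We refer to \cite[Sections 16, 21]{Mum} for the following facts. The space $V(X)=\Hom(E_0,X)\ot\BR$ is a vector space over the quaternions $\BH=\End(E_0)\ot\BR$. A line bundle $L$ has a {\em class} $[L]$, the quadratic form $v\mapsto\deg v^*L$ on $V(X)$. It is {\em Hermitian}, that is, invariant under unit quaternions. The rational N\'eron--Severi group is thereby identified with a dense set of Hermitian forms, which we call rational. Ample bundles correspond to positive definite forms. If $[L]$ is non-degenerate, then $H^*(L)$ is concentrated in the degree given by the {\em index} of $[L]$, the $\BH$-dimension of a maximal negative subspace. We write $Q<Q'$ if $Q'-Q$ is positive definite.

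A vector bundle has {\em slope} $Q$ if its pullback under some isogeny $\pi$ is filtered by line bundles of class $\pi^*Q$. This notion is compatible with duals, tensor products and translations. It is also compatible with direct images under isogenies, since $\pi^*\pi_*P$ is filtered by translates of $P$. A {\em standard} bundle of slope $Q$ is a sum of copies of $[n]_*L$, where $[L]=n^2Q$.

\begin{lemma}\label{factor}
Let $Q<Q'<Q''$ be rational, and let $P,P''$ have slopes $Q,Q''$. For all sufficiently divisible $n$, each morphism $P\to P''$ factors through a standard bundle $[n]_*L^{\oplus N}$ of slope $Q'$.
\end{lemma}
\begin{proof}
The bundle $[n]_*\cO$ is the Fourier--Mukai transform of the structure sheaf of $X^\vee[n]$, see \cite{Mu2}. So there is a surjection $t:[n]_*\cO\to\cO$ whose kernel is filtered by line bundles of class $0$.

A bundle $F$ of positive definite slope has no higher cohomology. Indeed, let $i$ be maximal such that $H^i(F\ot\alpha)\ne0$ for some $\alpha$ of class $0$. Then $t$ gives a surjection $H^i([n]^*(F\ot\alpha))\to H^i(F\ot\alpha)$, and for $i>0$ the source vanishes for suitable $n$. Applying this to $F=P^\vee\ot P''\ot\ker t$, we see that any $P\to P''$ lifts to a map $P\to[n]_*[n]^*P''$.

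It remains to factor the adjoint map $[n]^*P\to[n]^*P''$ through copies of $L$. The bundle $([n]^*P^\vee\ot L)\bt(L^{-1}\ot[n]^*P'')$ on $X\times X$ is filtered by line bundles of class $n^2((Q'-Q)\oplus(Q''-Q'))$. By Fujita's vanishing theorem \cite{Fu}, its product with the ideal of the diagonal has no $H^1$ for large $n$. So the composition map
\[
\Hom([n]^*P,L)\ot\Hom(L,[n]^*P'')\to\Hom([n]^*P,[n]^*P'')
\]
is onto.
\end{proof}

Let $f:X\to Y$ be surjective, and let $Q$ be non-degenerate on $\ker V(f)$. We write $f_*Q$ for the restriction of $Q$ to the orthogonal complement of $\ker V(f)$, viewed as a form on $V(Y)$. Its value at a point is the critical value of $Q$ on the fiber.

\begin{lemma}\label{push}
Let $P$ be the direct image of a line bundle under an isogeny onto $X$. Suppose that its slope $Q$ is non-degenerate of index $i$ on $\ker V(f)$. Then $Rf_*P=P'[-i]$ for a bundle $P'$ of slope $f_*Q$.
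\end{lemma}
\begin{proof}
Composing and factoring with isogenies, we may assume that $P$ is a line bundle and that $Z=\ker f$ is an abelian variety. Let $Z^\perp\subset X$ correspond to the orthogonal complement. After base change along the isogeny $Z^\perp\to Y$, the variety $X$ becomes $Z\times Z^\perp$ and $P$ becomes $L_1\bt L_2$. So the pullback of $Rf_*P$ is $R\Gamma(L_1)\ot L_2$.
\end{proof}

Let $\T(X)$ be the category with the objects of $D^b(\mathrm{Coh}\,X)$ and with morphism spaces $\bigoplus_n\Hom(F,F'[2n])$. All derived functors act on these categories. No signs appear, since all degrees are even.

Let $\Sigma$ be a set of real Hermitian forms. A {\em crossing} is a map of vector bundles $P\to P'$ whose slopes satisfy $Q<S<Q'$ for some $S\in\Sigma$. Let $\fI(\Sigma)$ be the ideal of $\T(X)$ generated by the crossings. For a given crossing, the admissible $S$ form an open subset of $\Sigma$. By Lemma~\ref{factor}, for each of them the crossing factors through a crossing between standard bundles of slopes $Q_1,Q_2$. Here $Q_1,Q_2$ are any rational forms with $Q<Q_1<S<Q_2<Q'$.

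Consider homomorphisms $X\xleftarrow{g}W\xrightarrow{f}Y$, where $f$ is surjective and $g$ is the projection onto a direct factor. Let $M$ be a line bundle on $W$, and put $\Psi(F)=Rf_*(g^*F\ot M)$. Call a form $S$ on $V(X)$ {\em regular} for $\Psi$ if $g^*S+[M]$ is non-degenerate of even index on $\ker V(f)$, and $V(g)$ is injective on the orthogonal complement of this kernel. In this case put $\Psi(S)=f_*(g^*S+[M])$.

\begin{lemma}\label{gauss}
If the regular $S\in\Sigma$ with $\Psi(S)\in\Sigma'$ are dense in $\Sigma$, then $\Psi(\fI(\Sigma))\subset\fI(\Sigma')$.
\end{lemma}
\begin{proof}
Regularity is an open condition, and the index is locally constant. The derivative of $S\mapsto\Psi(S)$ in a direction $D$ is the restriction of $g^*D$ to the orthogonal complement, which is positive definite if $D$ is. So $\Psi$ is strictly increasing on a convex neighborhood of a regular form. The ideal $\fI(\Sigma)$ is generated by crossings between standard bundles with slopes in such neighborhoods, at forms $S$ as in the statement. By Lemma~\ref{push}, $\Psi$ takes these to even shifts of crossings at $\Psi(S)$.
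\end{proof}

\subsection{Twisted convolution}
Let $J$ be a product of supersingular elliptic curves. We identify $J$ with $J^\vee$ by the product polarization, and let $\Pi$ be the Poincar\'e bundle on $J\times J$. Let $\beta$ be an isogeny of $J$ of degree prime to $p$ with $\beta^\vee=-\beta$, and put $B=(1\times\beta)^*\Pi$. By the theorem of the cube there are unique isomorphisms
\[
B_{a+a',b}\simeq B_{a,b}B_{a',b},\qquad B_{a,b+b'}\simeq B_{a,b}B_{a,b'},\qquad B_{b,a}\simeq B_{a,b}^{-1}
\]
compatible with the trivialization at the origin. All diagrams built from them commute, since functions on an abelian variety are constant. So
\[
X\star Y=Rm_*\bigl((X\bt Y)\ot B\bigr),
\]
with $m$ the addition map, is a monoidal structure on $\T=\T(J)$. Its unit is the skyscraper sheaf $\delta_0$.

Let $G=\ker(2\beta)$, an \'etale group. For $e\in G$ the bundle $x\mapsto B_{x,e}^2=\Pi_{x,2\beta e}$ is trivial. So there is a unique isomorphism $\sigma_e(x):B_{e,x}\to B_{x,e}$ which is the identity at $x=0$. By uniqueness it is multiplicative in $x$ and in $e$. It defines a half-braiding on $\delta_e$. We obtain a braided functor $\C(G,q)\to\Z(\T)$ from the pointed category of the quadratic form $q(e)=\sigma_e(e)$. (The opposite convention replaces $q$ by $q^{-1}$, which is harmless below.)

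The form $q$ is non-degenerate. Indeed, $\sigma_e$ trivializes the pullback of $\Pi_{e,-}$ along the $G$-torsor $-2\beta:J\to J$. The group $G$ acts on this section through the character $e'\mapsto(\sigma_e(e')\sigma_{e'}(e))^{\pm1}$. If this character is trivial, the section descends, so $\Pi_{e,-}$ is trivial and $e=0$. We write $\C_\beta=\C(G,q)$.

Now assume that $\dim J=4$. Put $X^*=[-1]^*X^\vee\ot\Delta^*B[4]$, where $\Delta$ is the diagonal. Serre duality for the projections $J\times J\to J$ gives natural isomorphisms
\begin{equation}\label{adj}
\begin{split}
\Hom(T,T'\star X)&\simeq\Hom(T\star X^*,T'),\\
\Hom(T,X\star T')&\simeq\Hom(X^*\star T,T').
\end{split}
\end{equation}

Let $\T_2=\T(J\times J)$. On $J^3$ consider the maps $g(a,c,b)=(a,b)$ and $f(a,c,b)=(c,a+c+b)$, and the line bundle $M=B_{a,c}B_{a,b}B_{c,b}$. Define an endofunctor of $\T_2$ and its right adjoint by
\[
\Phi(F)=Rf_*(g^*F\ot M),\qquad \Phi^R(F)=Rg_*(f^*F\ot M^{-1})[4].
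\]
The object $\Phi(X\bt Y)$ is the integral kernel of $X\star-\star Y$. Hence
\begin{equation}\label{kernel}
\Hom(T,X\star T'\star Y)\simeq\Hom(T'^\vee\bt T,\Phi(X\bt Y)).
\end{equation}
For $e\in G$ let $t_e$ be the autoequivalence of $\T_2$ with $t_e(X\bt Y)=(X\star\delta_e)\bt(\delta_e^{-1}\star Y)$. It is a translation composed with the twist by a line bundle. The half-braiding of $\delta_e$ gives an isomorphism $\Phi t_e\simeq\Phi$.

\begin{lemma}\label{mukai}
The identity functor is a direct summand of $\Phi\Phi^R$. The map $\bigoplus_{e\in G}t_e\to\Phi^R\Phi$ adjoint to the isomorphisms above is an isomorphism.
\end{lemma}
\begin{proof}
With $w=a+b$ we have $M\simeq B_{a,b}\,B_{c,w}\,\Pi_{c,-2\beta a}$. So $\Phi=\Theta_2\pi_*\Theta_1$ with the following factors. The functor $\Theta_1$ is the twist by $B$. The map $\pi(a,b)=(-2\beta a,a+b)$ is a Galois cover with group $G$, of order prime to $p$. The functor $\Theta_2$ is the Fourier--Mukai transform in the first variable, followed by a twist and a change of coordinates, so it is an equivalence \cite{Mu2}.

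The functor $\Theta_1$ carries $t_e$ to the deck transformation $(a,b)\mapsto(a+e,b-e)$. Both claims hold for $\pi_*$ and the isomorphisms given by deck transformations. These isomorphisms and those given by the half-braidings both come from isomorphisms between the same line bundles on $J^3$. So they differ by non-zero scalars.
\end{proof}

\subsection{Construction of the trivialization}
The class of $B$ is $(a,b)\mapsto\omega(a,b)$, where $\omega$ is a symplectic form on $V(J)$ invariant under unit quaternions. Such a form is the real part of a skew-Hermitian form over $\BH$, and these are classified by their rank. So we may write
\[
V(J)=\BR^2\ot_\BR\BH^2,\qquad\omega=\omega_0\ot\langle\,,\rangle,
\]
with $\omega_0$ the area form on $\BR^2$ and $\langle\,,\rangle$ the Euclidean product on $\BH^2$. For a real quadratic form $s$ on $\BR^n$, the form $s\ot\langle\,,\rangle$ is Hermitian. If it is non-degenerate, its index is even.

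For distinct lines $x,y\subset\BR^2$ define a quadratic form by $s_{xy}(u+v)=\omega_0(u,v)$ for $u\in x$, $v\in y$. Then $s_{yx}=-s_{xy}$, and for $a\in\BR^2$, $u\in x$, $v\in y$,
\begin{equation}\label{shift}
s_{xy}(a+u)=s_{xy}(a)+\omega_0(u,a),\qquad s_{xy}(a+v)=s_{xy}(a)+\omega_0(a,v).
\end{equation}
The $s_{xy}$ are exactly the forms with the same determinant as $a_1a_2$. Let $\Sigma$ be the set of all $S_{xy}=s_{xy}\ot\langle\,,\rangle$. It is a connected real analytic surface, and $-\Sigma=\Sigma$. The pairs with non-degenerate sum are dense in $\Sigma\times\Sigma$, since they are defined by the non-vanishing of an analytic function and include the diagonal.

\begin{lemma}\label{swap}
Suppose that $x$ and $x'$ both differ from $y$ and $y'$. Put $S=S_{xy}\oplus S_{x'y'}$ and $S'=S_{x'y}\oplus S_{xy'}$.
\begin{enumerate}
\item[(i)] If $s_{xy}+s_{x'y'}$ is non-degenerate, then $S$ is regular for $\Phi$ and $\Phi(S)=S'$. It is also regular for $Rm_*(-\ot B)$, with value $S_{xy'}$.
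\item[(ii)] If $s_{x'y}+s_{xy'}$ is non-degenerate, then $S'$ is regular for $\Phi^R$ and $\Phi^R(S')=S$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may drop the factor $\BH^2$ and compute on $(\BR^2)^3$. The form $g^*S+[M]-f^*S'$ is
\begin{multline*}
s_{xy}(a)+s_{x'y'}(b)+\omega_0(a,c)+\omega_0(a,b)+\omega_0(c,b)\\
+s_{yx'}(c)-s_{xy'}(a+c+b).
\end{multline*}
By \eqref{shift} it is invariant under translating $(a,c,b)$ by the subspace
\[
N=\{(u-v,\ v+u',\ v'-u')\mid u\in x,\ v\in y,\ u'\in x',\ v'\in y'\}.
\]
Both $f$ and $g$ are isomorphisms on $N$. The form $g^*S+[M]$ restricts to $s_{xy}+s_{x'y'}$ on $\ker f$, and $f^*S'-[M]$ restricts to $s_{x'y}+s_{xy'}$ on $\ker g$. In both cases $N$ is the orthogonal complement of the kernel, and on $N$ the two forms equal $f^*S'$ and $g^*S$ respectively. This proves the claims on $\Phi$ and $\Phi^R$. Convolution is the case $c=0$.
\end{proof}

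Let $\fI=\fI(\Sigma)\subset\T$ and $\fI_2=\fI(\Sigma\oplus\Sigma)\subset\T_2$.

\begin{lemma}\label{ideal}
\begin{enumerate}
\item[(i)] The ideal $\fI$ is non-zero and idempotent. It is preserved by $X\mapsto X^\vee$, by $X\mapsto X^*$, and by convolution with $\delta_e$ on either side.
\item[(ii)] The external product induces an equivalence $\Mod(\T\ot\T,\fI\ot\fI)\simeq\Mod(\T_2,\fI_2)$.
\item[(iii)] We have $\fI\star\fI\subset\fI$, and $\Phi(\fI_2)$ generates $\fI_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A non-zero map $L^{-1}\to L$ with $L$ sufficiently ample is a crossing. Consider any crossing at $S\in\Sigma$, and choose a basis of $\BR^2$ in which $S$ comes from $a_1a_2$. The forms $\sqrt{1+4t^2}\,a_1a_2+t(a_1^2+a_2^2)$ have the same determinant. So there are $S_-<S_+$ in $\Sigma$ arbitrarily close to $S$. Factoring through a rational slope between $S_-$ and $S_+$ writes the crossing as a composite of two crossings. The functors listed change slopes at most by a sign, up to an even shift.

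(ii) An external product of crossings is a crossing. Conversely, $\fI_2$ is generated by crossings between standard bundles whose slopes are orthogonal sums. Such bundles are sums of external products, so the K\"unneth formula shows that $\fI\bt\fI$ generates $\fI_2$.

The K\"unneth formula also shows that $\T\ot\T\to\T_2$ is faithful, and that its cokernel on morphisms is spanned by products of two morphisms of odd degree. By Lemma~\ref{compare} it suffices to show that $j_2uj_1=0$ for crossings $j_1,j_2$ and $u$ of odd degree. Choose admissible $S_i\in\Sigma$ for $j_i$ with $S_2-S_1$ non-degenerate, and hence of even index. Factor $j_i$ through copies of $[n]_*L_i$ with slope close to $S_i$. The bundle $[n]^*[n]_*L_1$ is filtered by translates of $L_1$. So $\Ext^*([n]_*L_1,[n]_*L_2)$ is concentrated in a single even degree, and $j_2uj_1=0$.

(iii) By Lemmas~\ref{gauss} and \ref{swap}, we have $\fI\star\fI\subset\fI$, and both $\Phi$ and $\Phi^R$ preserve $\fI_2$. By Lemma~\ref{mukai} each $j\in\fI_2$ is a retract of $\Phi\Phi^R(j)$.
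\end{proof}

\begin{proposition}\label{construct}
If $\dim J=4$, then $\A=\Mod(\T,\fI)$ has the structure of a trivialization of $\C_\beta$.
\end{proposition}
\begin{proof}
Extend $\star$ cocontinuously to $\Mod(\T)$. Since $\fI\star\fI\subset\fI$, a product of telescopes is a telescope. So $\A$ is closed under $\star$.

We claim that $\widetilde{h_{\delta_0}}$ is a unit for $\A$. By \eqref{adj} we have $(F\star h_X)(T)=F(T\star X^*)$ for every module $F$. So $-\star P$ is exact for a telescope $P=\mathrm{colim}\,h_{X_n}$. It also preserves null modules. Indeed, $j\in\fI$ followed by one transition map $i$ of the telescope acts through $j\star i^*\in\fI$. Therefore $\widetilde{h_{\delta_0}}\star P\to P$ is an almost isomorphism of firm modules, and so an isomorphism. The same holds on the other side, and it extends to all firm modules by taking colimits. The triangle axiom is inherited from $\Mod(\T)$. Thus $\A$ is monoidal.

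Convolution with $\delta_e$ preserves $\A$. So $e\mapsto h_{\delta_e}\star\widetilde{h_{\delta_0}}$, with the half-braidings $\sigma_e$, is a braided functor $\C_\beta\to\Z(\A)$.

Put $\A_2=\Mod(\T_2,\fI_2)$. By Lemma~\ref{ideal}, the functor $X\ot Y\mapsto X\bt Y$ gives $\A\bt\A\simeq\A_2$, and the functor $T'\ot T\mapsto T'^\vee\bt T$ gives $\End(\A)=\A^\vee\bt\A\simeq\A_2$. By \eqref{kernel} and cocontinuity, these equivalences identify the two-sided multiplication $\A\bt\A\to\End(\A)$ with $\Phi_!$.

By Lemmas~\ref{compare} and \ref{ideal}(iii), $\Phi_!$ has a cocontinuous conservative right adjoint, which is therefore monadic. By Lemma~\ref{mukai} the balancing isomorphisms identify its monad with $\bigoplus_e(t_e)_!$. This is the monad of the algebra $\bigoplus_e\delta_e\bt\delta_e^{-1}$, whose modules in $\A\bt\A^\mop$ form $\A\bt_{\C_\beta}\A^\mop$. Hence $\A\bt_{\C_\beta}\A^\mop\to\End(\A)$ is an equivalence. The category $\A$ is dualizable, and it is non-zero because $\fI\ne0$. Lemma~\ref{crit} completes the proof.
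\end{proof}

\subsection{The Witt group of metric groups}
Let $\W_{pt}=\bigoplus_{\ell\ne p}\W_{pt}(\ell)$ be the Witt group of metric groups over $\kk$, written additively. As in \cite[Section 5.3]{DMNO}, it embeds into $\W_{fin}$ by the uniqueness of completely anisotropic representatives. The group $\W_{pt}(\ell)$ has order $4$ for odd $\ell$ and order $16$ for $\ell=2$.

Let $A_\ell\in\W_{pt}(\ell)$ be the class of the anisotropic plane. This is the group $\mathbb F_{\ell^2}$ with the form given by the norm and a primitive $\ell$th root of unity. It has order $2$. For odd $\ell$, it generates the subgroup of $\W_{pt}(\ell)$ of classes whose order as a metric group is a square.

\begin{theorem}\label{collapse}
Let $\kk$ have odd characteristic $p$. The kernel of $\W_{pt}\to\Pic(\BrTens)$ contains $A_\ell$ for every prime $\ell\ne p$, and it has index at most $16$.
\end{theorem}
\begin{proof}
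Denote the kernel by $K$. Let $\beta_1,\beta_2$ be endomorphisms of supersingular elliptic curves, of degrees prime to $p$, with $\beta_i^\vee=-\beta_i$. The construction of $\C_\beta$ takes products of abelian varieties to orthogonal sums, and $\C_{-\beta}=\C_\beta^\rev$. Applying Proposition~\ref{construct} to $(\beta_1,\beta_2,\beta_2,-\beta_2)$ gives
\begin{equation}\label{pair}
[\C_{\beta_1}]+[\C_{\beta_2}]\in K.
\end{equation}
By Deuring's theorem \cite[Chapter 13]{La}, if $p$ is inert in an imaginary quadratic field, then the ring of integers $O$ of this field acts on a supersingular curve $E$. Duality restricts to complex conjugation on $O$, and $E[m]\simeq O/m$ for $m$ prime to $p$.

Fix $\ell\ne p$. By Dirichlet's theorem there is a prime $N\equiv3\pmod 8$ modulo which $\ell$ and $p$ are non-residues. Then $2$, $\ell$ and $p$ are inert in $\BQ(\sqrt{-N})$. Let $\beta=\sqrt{-N}$, and for $d\in\{1,\ell\}$ let $q_d$ be the form on $E[2d\beta]\simeq O/2d\beta$ attached to $d\beta$. Multiplying $\beta$ by $d$ replaces $B$ by $B^d$, and $(\alpha\times\alpha)^*B\simeq B^{|\alpha|^2}$ for $\alpha\in O$. By the uniqueness of $\sigma_e$ we get
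\[
q_d=q_1^d\ \text{ on }E[2\beta],\qquad q_d(\alpha e)=q_d(e)^{|\alpha|^2}.
\]

The $N$-primary parts of $q_1$ and $q_\ell$ are forms $q$ and $q^\ell$ on $\BZ/N$. Their classes cancel, since $-\ell$ is a square modulo $N$. Every other primary part is $O/r^m$ with the form $\zeta^{|x|^2}$, where $r\in\{2,\ell\}$ and $r^m$ exactly divides $2d$. For this form to be well defined we need $\zeta^{r^m}=1$, because $O$ has an element of trace $1$. For $m=1$ we obtain $A_r$. The only other case is $r^m=4$, where $2O/4O$ is a Lagrangian subgroup. So $[\C_{\ell\beta}]+[\C_\beta]$ equals $(A_2+A_\ell)+A_2$ for odd $\ell$, and $0+A_2$ for $\ell=2$. By \eqref{pair}, $A_\ell\in K$.

The quotient of $\W_{pt}$ by all the $A_\ell$ is the sum of a group of order $8$, coming from $\ell=2$, and of a group $\Gamma=\bigoplus_{\ell\ne2,p}\BZ/2$. The projection to $\Gamma$ records the odd part of the order of a metric group modulo squares. Fix an odd prime $N_0\ne p$ such that $-N_0$ is a non-residue modulo $p$. Let $n$ be odd, positive and a non-zero square modulo $p$. Then $p$ is inert in $\BQ(\sqrt{-nN_0})$ and in $\BQ(\sqrt{-N_0})$. So \eqref{pair} applies with $\beta_1^2=-nN_0$ and $\beta_2^2=-N_0$, and gives a metric group of order $16nN_0^2$ whose class is in $K$. Hence the image of $K$ has index at most $2$ in $\Gamma$, and $K$ has index at most $16$.
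\end{proof}

\begin{example}
The class $A_2$ is that of the three-fermion category: the group $(\BZ/2)^2$ with the form equal to $-1$ on all non-zero elements. This category is completely anisotropic. Nevertheless, in odd characteristic it has a trivialization $\A$, and in particular its ind-completion is $\Z(\A)$. By Theorem~\ref{main}, no such $\A$ is rigid or has a finite point.
\end{example}

\subsection{Open questions}
We end with two questions that our arguments leave open.

\begin{question}
Is the image of $\W_{pt}$ in $\Pic(\BrTens)$ zero in odd characteristic? Theorem~\ref{collapse} gives only an upper bound on its order.
\end{question}

\begin{question}
Does Theorem~\ref{main} remain true if in (i) one only asks that $\E\simeq\Z(\A)$ for a rigid $\A$, with $\E$ invertible but without assuming that $\A$ is an invertible $1$-morphism? For finite cp-rigid $\A$ this follows from \cite{DS}.
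\end{question}

\end{document}
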